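\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,hyperref}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\mmse}{mmse}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\title{Mutual information for deep neural networks\\ of proportional width}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study Bayes-optimal learning of a random multi-layer perceptron from order $d^2$ examples, where $d$ is the input dimension. The network has any fixed number of hidden layers, every width is proportional to $d$, and every weight matrix is unknown. For smooth odd activations without a linear component, we prove single-letter formulas for the limits of the mutual information and of the generalization error. For any smooth odd activation, such as $\tanh$, and Gaussian weights, we prove an asymptotically exact reduction to the denoising of products of consecutive weight matrices. The proof is an adaptive interpolation along a multidimensional differential equation. We also explain what is missing for activations that are not odd.
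\end{abstract}

\section{Introduction}
Large neural networks are often trained on a number of examples comparable to their number of weights. One would like to know how well any algorithm can do with this much data. The teacher--student model \cite{GD} makes the question precise: labels are produced by a random network, and the learner knows its architecture and the law of its weights. The basic quantity is the mutual information between the weights and the data.

Rigorous formulas were first obtained without hidden units \cite{BKMMZ}. Reference \cite{Aubin} treated one hidden layer of bounded width, following the replica computation of \cite{Schwarze}. For deep networks whose widths are proportional to $d$, a formula valid for order $d$ examples was conjectured in \cite{CKZ} and proved in \cite{CTBB}. With so few examples the network is equivalent to a linear model, and \cite{CKZ} singled out the case of order $d^2$ examples as an open problem. That case was solved for one hidden layer with quadratic activation, heuristically in \cite{MTMKZ} and rigorously in \cite{XMZK}. Predictions for other activations and one hidden layer are in \cite{BCNPS1,NB}. The multi-layer formulas of \cite{Gabrie} concern a different task, in which the weights are known.

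The closest work is that of Barbier, Camilli, Nguyen, Pastore and Skerk \cite{BCNPS2}, who apply the replica method to deep networks with order $d^2$ examples. At arbitrary depth they require the Hermite coefficients of degrees $0$, $1$ and $2$ of the activation to vanish, their example being $\tanh$ with its linear part removed. With two hidden layers they allow a linear part, and find that the product of the two weight matrices needs its own order parameter. Their analysis is not rigorous, although they outline a possible proof by adaptive interpolation for one hidden layer. We know of no rigorous formula in this regime for two or more hidden layers.

Here we determine the mutual information at every depth for smooth odd activations without a linear part. When a linear part is present, we identify the order parameters at every depth and reduce the problem to matrix denoising.

Our starting point is the form that Luneau, Barbier and Macris \cite{LBM} gave to the adaptive interpolation of \cite{BM} for finite-rank tensors. The interpolation path solves a multidimensional differential equation. Liouville's formula bounds the Jacobian of its flow from below, and so the path avoids the parameters at which the overlap matrix fails to concentrate. We use the same mechanism for both bounds. Our vector field is the secant field from uniqueness proofs for Hamilton--Jacobi equations, used for inference in \cite{Mourrat}. The resulting formula is of Hopf type \cite{BE}, as in \cite{CMX}; see also \cite{Reeves}.

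Depth calls for two further ingredients. First, two samples from the posterior are networks with an unknown dependence between them. We therefore prove a kernel recursion that holds for \emph{every} coupling of two random networks. Second, the overlap matrices have size of order $d$, whereas the concentration results of \cite{Barbier,LBM} are for fixed size. We prove concentration simultaneously along $\exp(O(d\ln d))$ directions.

Section~\ref{sec:model} states the results. Section~\ref{sec:interp} sets up the interpolation and Section~\ref{sec:bounds} derives the two bounds. The two ingredients above are in Sections~\ref{sec:time} and~\ref{sec:conc}. Section~\ref{sec:disc} discusses what remains open. The appendices contain the approximation arguments and the proofs of the corollaries.

\section{Learning a deep network of proportional width}\label{sec:model}
Fix $L\ge2$. The widths $k_0=d,k_1,\dots,k_L$ satisfy $k_l/d\to\gamma_l\in(0,\infty)$. The matrices $W_l\in\R^{k_l\times k_{l-1}}$ are independent, and $\sqrt{k_{l-1}}\,W_l$ has i.i.d.\ entries of law $P_W$. The readout $v\in\R^{k_L}$ is independent of them and has i.i.d.\ entries of law $P_v$. The network is
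\[
h_0=x,\qquad z_l=W_lh_{l-1},\qquad h_l=\sigma(z_l),\qquad f(x)=v\cdot h_L/\sqrt{k_L}.
\]
We observe $v$, independent inputs $x_1,\dots,x_n\sim\mathcal N(0,I)$, and the labels
\[
y_s=\varphi(f(x_s))+\sqrt\Delta\,Z_s,\qquad \Delta>0,\qquad n/d^2\to\alpha\in(0,\infty).
\]
The letter $Z$, with any decoration, denotes independent standard Gaussian noise. We study
\[
I_d\coloneqq d^{-2}\,I(W_1,\dots,W_L;\,y_1,\dots,y_n\mid v,x_1,\dots,x_n)
\]
under the following standing assumptions.
\begin{itemize}
\item $\sigma$ is odd and $C^3$, its first three derivatives are bounded, and $\E\sigma(Z)^2=1$.
\item $P_W$ is symmetric, and $P_W$ and $P_v$ have second moment $1$.
\item $\varphi$ is continuous almost everywhere and grows at most linearly.
\end{itemize}
Define
\[
\mu\coloneqq\E\sigma'(Z),\qquad \rho(t)\coloneqq\sigma(t)-\mu t,\qquad g(s)\coloneqq\E\big[\rho(Z)\rho(sZ+\sqrt{1-s^2}Z')\big].
\]
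The Hermite expansion of $\rho$ has no term of degree less than $3$. Hence $g$ is a power series with nonnegative coefficients and no term of degree less than $3$. It is $C^2$ on $[0,1]$, and $g(1)=1-\mu^2$. For $\kappa,q\in[0,1]$ and $w\sim P_W$, let
\begin{align*}
J(\kappa)&\coloneqq I\big(Z';\ \varphi(\sqrt\kappa Z+\sqrt{1-\kappa}Z')+\sqrt\Delta Z''\,\big|\,Z\big),\\
\Sigma(q)&\coloneqq\sup_{r\ge0}\big\{I(w;\sqrt r\,w+Z)-\tfrac r2(1-q)\big\}.
\end{align*}
For example, $J(\kappa)=\frac12\ln(1+\frac{1-\kappa}\Delta)$ if $\varphi(t)=t$, and $\Sigma(q)=-\frac12(q+\ln(1-q))$ if $P_W$ is Gaussian.

\begin{theorem}[Mutual information at any depth]\label{th:main}
Assume $\mu=0$. With $\mathsf v\sim P_v$,
\begin{equation}\label{eq:main}
\lim_{d\to\infty}I_d=\inf\Big\{\sum_{l=1}^{L-1}\gamma_{l-1}\gamma_l\Sigma(q_l)+\gamma_{L-1}\gamma_L\E\,\Sigma(q_L(\mathsf v))+\alpha J(\kappa)\Big\}.
\end{equation}
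The infimum is over $q_1,\dots,q_{L-1}\in[0,1]$ and measurable $q_L:\R\to[0,1]$, and
\[
e_0=1,\qquad e_l=g(q_le_{l-1})\quad(1\le l<L),\qquad \kappa=\E\big[\mathsf v^2g(q_L(\mathsf v)e_{L-1})\big].
\]
\end{theorem}

\begin{corollary}[Generalization error]\label{cor:gen}
Assume $\mu=0$ and $\varphi(t)=t$. For all but countably many $\alpha$, the quantity $\kappa$ has the same limit $\kappa^*$ along all minimizing sequences of \eqref{eq:main}. For these $\alpha$, the minimum mean-square error for predicting $f$ at a new input converges to $1-\kappa^*$.
\end{corollary}

When $\mu\ne0$, the products $P_{lm}\coloneqq W_l\cdots W_{m+1}$, $0\le m<l\le L$, play a role. Moreover, $P_{Ll}^Tv$ acts as a nonuniform readout for layer $l$. We discretize these readouts.

Fix a large integer $M$ and cut each layer into $M$ groups of consecutive neurons, with sizes differing by at most one. The groups of the hidden layers are called \emph{classes}. The whole input layer counts as one class. Let $V_L$ be the quantile function of $P_v$, and let $V_l$, for $l<L$, be that of $\mathcal N(0,1)$. Let $b_l\in\R^{k_l}$ be the unit vector obtained by normalizing the vector equal to $\int_{(s-1)/M}^{s/M}V_l$ on the $s$th group.

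A \emph{block} is a pair $j=(c,c')$ of classes, with $c$ in layer $l$ and $c'$ in layer $m<l$. Let $\cJ$ be the set of blocks and $N_j=|c||c'|$. Let $X^\circ_j$ be the $c\times c'$ submatrix of $\sqrt{k_m}P_{lm}$. Its entries have variance $1$. For $r\in[0,\infty)^\cJ$ and $q\in[0,1]^\cJ$, put
\[
(r,q)\coloneqq\frac1{2d^2}\sum_jN_jr_jq_j,\qquad
\iota_d(r)\coloneqq\frac1{d^2}I\big(W;(\sqrt{r_j}X_j^\circ+Z_j)_{j\in\cJ}\big),
\]
and $\Sigma_d(q)\coloneqq\sup_{r\ge0}\{\iota_d(r)-(r,\one-q)\}$. Set $e_c=1$ for the input class. For a class $c$ in layer $l\ge1$, define recursively
\begin{equation}\label{eq:rec}
\omega_c=\sum_{m<l}\mu^{2(l-m-1)}\sum_{c'\text{ in layer }m}\frac{|c'|}{k_m}\,q_{cc'}\,e_{c'},\qquad e_c=g(\omega_c),
\end{equation}
with $0^0=1$. Finally let
\[
K(q)\coloneqq\sum_{l=0}^L\mu^{2(L-l)}\sum_{c\text{ in layer }l}e_c\sum_{a\in c}b_{l,a}^2,\qquad
\Phi_{d,M}\coloneqq\min_{q\in[0,1]^\cJ}\{\Sigma_d(q)+\alpha J(K(q))\}.
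\]
The quantities $\omega_c$ and $K$ are nondecreasing in $q$ and equal $1$ at $q=\one$, so they lie in $[0,1]$.

\begin{theorem}[Reduction to matrix denoising]\label{th:red}
Assume $P_W=\mathcal N(0,1)$. For any $\mu$,
\[
\lim_{M\to\infty}\limsup_{d\to\infty}|I_d-\Phi_{d,M}|=0.
\]
\end{theorem}

\noindent\textbf{Important remark:} The function $\iota_d$ does not involve $\sigma$, $\varphi$ or the data, but it still depends on $d$. We neither evaluate it nor prove that it converges. The next statement gives a case in which its evaluation is not needed.

\begin{corollary}\label{cor:tanh}
Assume $L=2$, $P_W=\mathcal N(0,1)$, $P_v=\delta_1$ and $\varphi(t)=t$. There is $\alpha_0>0$ such that, for $\alpha\le\alpha_0$,
\[
\lim_{d\to\infty}I_d=\inf_{q:\R\to[0,1]}\Big\{\gamma_1\E\,\Sigma(q(Z))+\alpha J\big(\mu^4+\mu^2\E[Z^2g(q(Z))]\big)\Big\}.
\]
\end{corollary}

\paragraph{The regular model.}
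Both theorems follow from a result on a more regular model. In it, $\varphi$ is $C^2$ and is bounded together with its first two derivatives, and $f=b_L\cdot h_L$. The weights are functions of independent standard Gaussian matrices $G=(G_1,\dots,G_L)$, in one of two ways.
\begin{itemize}
\item[(A)] $\mu=0$ and $W_l=\tau(G_l)/\sqrt{k_{l-1}}$. Here $\tau$ is odd, smooth and Lipschitz, acts entrywise, and satisfies $\E\tau(Z)^2=1$. Each layer $l<L$ is a single class, and we keep only the blocks with $m=l-1$.
\item[(B)] $P_W=\mathcal N(0,1)$, $\tau(t)=t$, and $W_l=(I-b_lb_l^T)G_l/\sqrt{k_{l-1}}+b_lb_{l-1}^T$.
\end{itemize}
The functions $\iota_d$ and $\Sigma_d$ are always computed with i.i.d.\ weights of law $P_W$. Let $\varrho$ be the quadratic Wasserstein distance between $P_W$ and the law of $\tau(Z)$. Let $\tilde I_d$ be the normalized mutual information of the regular model.

\begin{theorem}[Matching bounds]\label{th:reg}
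We have $\limsup_d|\tilde I_d-\Phi_{d,M}|\le C\varrho$, with $C$ independent of $\tau$.
\end{theorem}

Sections~\ref{sec:interp}--\ref{sec:conc} deal only with the regular model. Put $\eta_0=x$ and $\eta_l=\rho(z_l)$. Since $W_l^Tb_l=b_{l-1}$ in case (B), in both cases
\begin{equation}\label{eq:expand}
z_l=\sum_{m<l}\mu^{l-m-1}P_{lm}\eta_m,\qquad f=\sum_{l=0}^L\mu^{L-l}\,b_l\cdot\eta_l .
\end{equation}

\paragraph{Conventions.}
Constants $C$ do not depend on $d$. We write $|\cdot|$ for Euclidean and Frobenius norms and $\|\cdot\|$ for operator norms. The expectation over a new standard Gaussian input $x$ is $\E_x$, and $\|Y\|_p=(\E_x|Y|^p)^{1/p}$.

We write $A\prec B$ if $|A|\le\Theta B$ for a random variable $\Theta$ with $\E\Theta^p\le C_{p,\varepsilon}d^\varepsilon$ for all $p,\varepsilon>0$, uniformly in neuron indices. This relation is preserved by products, by maxima over polynomially many indices, and by integrating out variables on which $B$ does not depend.

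The \emph{Poincar\'e inequality} means the bound $\E|H-\E H|^p\le C_p\E|\nabla H|^p$ for a function $H$ of a standard Gaussian vector \cite{Pisier}. We use repeatedly that odd functions of $x$, such as $z_l$, $h_l$, $\eta_l$ and $f$, are centered. The norms $\|W_l\|$ have bounded moments and exceed a suitable constant with exponentially small probability. Also $\|b_l\|_\infty\le Cd^{-1/2}$.

\section{Adaptive path interpolation}\label{sec:interp}
For $j=(c,c')$, let $X_j$ be the projection of the $c\times c'$ submatrix of $\sqrt{k_m}P_{lm}$ onto the Euclidean ball of radius $\sqrt{N_j}$. Write $X=(X_j)_{j\in\cJ}$, and let $X_{lm}$ be the $k_l\times k_m$ matrix assembled from these blocks.

The projection has little effect. Indeed, the block built from the matrices $\tau(G_l)/\sqrt{k_{l-1}}$ has mean squared norm $N_j$. By the Poincar\'e inequality, its norm differs from $\sqrt{N_j}$ by $\prec1$. The rank-one corrections in case (B) change it by $\prec d^{1/2}$ in Frobenius norm. So $X_j$ is within $\prec d^{1/2}$ of that block, and
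\begin{equation}\label{eq:XP}
|X_{lm}-\sqrt{k_m}P_{lm}|\prec d^{1/2}.
\end{equation}

For $t\in[0,1]$ and $r\in[0,\infty)^\cJ$, we observe
\begin{equation}\label{eq:obs}
\begin{cases}
\text{a Poisson number, of mean }\alpha(1-t)d^2,\text{ of examples }(x_s,y_s),\\
\sqrt{r_j}\,X_j+Z_j\quad\text{for all }j\in\cJ.
\end{cases}
\end{equation}
Call these observations $\cF$ and write $\langle\cdot\rangle$ for the posterior average. A \emph{replica} $W'$ is an independent sample from the posterior, and primes mark quantities computed from it. By Bayes' rule, $W$ and any number of replicas form an exchangeable family (the Nishimori identity). In particular, each replica has the prior law.

Let $\hat X$ and $\sC$ be the posterior mean and covariance of $X$. The interpolating free entropy and the mean overlaps are
\[
F(t,r)\coloneqq\frac1{2d^2}\sum_jr_j\E|X_j|^2-\frac1{d^2}I(W;\cF),\qquad
q_j(t,r)\coloneqq\frac{\E[X_j\cdot X_j']}{N_j}=\frac{\E|\hat X_j|^2}{N_j}\in[0,1].
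\]
In this section and the next, gradients $\nabla$ are taken for the inner product $(\cdot,\cdot)$. The standard derivative formulas for Gaussian channels \cite{GSV,PP} give
\begin{equation}\label{eq:imm}
\nabla F=q,\qquad \frac{\partial q_j}{\partial r_i}=\frac1{N_j}\E|\sC_{ij}|^2\ge0,
\end{equation}
where $\sC_{ij}$ is the posterior covariance of $X_i$ and $X_j$. Since $X$ and $\varphi$ are bounded, $F$ and $q$ are $C^1$ in $(t,r)$.

The same references show that $\psi(r)\coloneqq(r,\one)-\iota_d(r)$ is convex, with gradient in $[0,1]^\cJ$. Note that $\Sigma_d(p)=\sup_{r\ge0}\{(p,r)-\psi(r)\}$. This function is convex, lower semicontinuous and zero at $p=0$.

For $\varphi$ as in the regular model, $J$ is $C^2$, concave and nonincreasing on $[0,1]$. This is proved in \cite[Appendix B.2]{BKMMZ}, where $-J$ is, up to a constant, the function $\Psi_{P_{\rm out}}$. Set
\[
\Psi\coloneqq-\alpha\,J\circ K .
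\]
Consider the nonnegative functions whose first and second partial derivatives are all nonnegative. They are closed under sums, products and composition with $g$, so $K$ is one of them. Hence \emph{all first and second partial derivatives of $\Psi$ are nonnegative}. They are also bounded uniformly in $d$.

Fix $r_*$, independent of $d$ and $\tau$, with $r_*\ge1+\sup\|\nabla\Psi\|_\infty$. Let $\cR=[0,r_*]^\cJ$. One example carries a bounded amount of information, so making their number Poisson costs $o(1)$. Together with the estimates on $X_j$ above and Lemma~\ref{lem:cont} in Appendix~\ref{app:approx}, this gives
\begin{equation}\label{eq:ends}
F(0,\epsilon)=-\tilde I_d+O(|\epsilon|)+o(1),\qquad \sup_{r\in\cR}|F(1,r)-\psi(r)|\le C\varrho+o(1),
\end{equation}
with $C$ independent of $\tau$. The next statement is proved in Sections~\ref{sec:time} and~\ref{sec:conc}.

\begin{proposition}[Time-derivative]\label{prop:time}
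The error $\cE(t,r)\coloneqq\partial_tF(t,r)+\Psi(q(t,r))$ satisfies
\[
\int_0^1\!\int_\cR|\cE|\,dr\,dt\to0.
\]
\end{proposition}

Let $U(t,r)$ be a $C^2$ function, possibly depending on $d$. Suppose that $p(t,r)\coloneqq\nabla U(t,r)$ lies in $[0,1]^\cJ$ and that the second derivatives of $U$ are bounded uniformly in $d$. For $\epsilon\in(0,1)^\cJ$, we choose the path $R(\cdot,\epsilon)$ that solves
\begin{equation}\label{eq:ode}
R'=\mathcal V\big(p(t,R),q(t,R)\big),\quad R(0)=\epsilon,\qquad\text{where}\quad \mathcal V(p,q)\coloneqq\int_0^1\nabla\Psi(p+s(q-p))\,ds .
\end{equation}
The field is $C^1$ and its coordinates lie in $[0,r_*-1]$. So the solution exists on $[0,1]$, is unique, and stays in $\cR$.

\begin{proposition}[Sum-rule]\label{prop:sum}
We have
\begin{equation}\label{eq:sum}
(F-U)(0,\epsilon)=(F-U)(1,R(1,\epsilon))+\int_0^1\big[\partial_tU+\Psi(\nabla U)-\cE\big](t,R(t,\epsilon))\,dt .
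\end{equation}
For each fixed $s\in(0,1)$, the average over $\epsilon\in(0,s)^\cJ$ of the term containing $\cE$ tends to $0$.
\end{proposition}
\begin{proof}
By construction $(\mathcal V(p,q),q-p)=\Psi(q)-\Psi(p)$. Along the path, therefore,
\[
\frac d{dt}(F-U)=\cE-\Psi(q)-\partial_tU+\Psi(q)-\Psi(p),
\]
and \eqref{eq:sum} follows. The divergence of the field in \eqref{eq:ode} is
\[
\sum_{i,j}\frac{\partial \mathcal V_i}{\partial q_j}\frac{\partial q_j}{\partial r_i}+\sum_{i,j}\frac{\partial \mathcal V_i}{\partial p_j}\frac{\partial p_j}{\partial r_i}.
\]
Every term of the first sum is nonnegative, by \eqref{eq:imm} and the signs of the derivatives of $\Psi$. The second sum is at least $-C$. By Liouville's formula, the injective $C^1$ map $\epsilon\mapsto R(t,\epsilon)$ has Jacobian determinant at least $e^{-C}$. Changing variables as in \cite{LBM},
\[
\int_{(0,s)^\cJ}|\cE(t,R(t,\epsilon))|\,d\epsilon\le e^C\int_\cR|\cE(t,r)|\,dr .
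\]
We conclude by Proposition~\ref{prop:time}.
\end{proof}

\section{Matching bounds}\label{sec:bounds}
Theorem~\ref{th:reg} follows from two choices of $U$. For $p\in[0,1]^\cJ$, set
\[
U_p(t,r)\coloneqq(p,r)-\Sigma_d(p)+(1-t)\Psi(p).
\]
Then $\max_pU_p(0,0)=-\Phi_{d,M}$.

\subsection{Lower bound on the free entropy}
Take $U=U_p$, where $p$ attains this maximum. Then $\partial_tU+\Psi(\nabla U)=0$, and $U(1,r)\le\psi(r)$ by the definition of $\Sigma_d$. Average \eqref{eq:sum} over $\epsilon\in(0,s)^\cJ$ and use \eqref{eq:ends}. We get
\[
-\tilde I_d+\Phi_{d,M}\ge-C\varrho-Cs-o(1).
\]
Let $d\to\infty$ and then $s\to0$.

\subsection{Upper bound on the free entropy}
The function $U^*=\max_pU_p$ is Lipschitz on $\R\times\R^\cJ$, uniformly in $d$. Choosing $p=\nabla\psi(r)$ shows that $U^*(1,r)\ge\psi(r)$. Let $U$ be the convolution of $U^*$ with a smooth probability density supported in the ball of radius $\delta\in(0,1)$. Then $|U-U^*|\le C\delta$, and for fixed $\delta$ the second derivatives of $U$ are bounded uniformly in $d$.

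At a point where $U^*$ is differentiable, $(\partial_tU^*,\nabla U^*)=(-\Psi(p),p)$ for any maximizer $p$. Hence
\[
\partial_tU(t,r)=-\overline{\Psi(p)},\qquad\nabla U(t,r)=\bar p,
\]
where the bar is an average over maximizers at points within $\delta$ of $(t,r)$. Each of these satisfies $U_p(t,r)\ge U^*(t,r)-C\delta\ge U_{\bar p}(t,r)-C\delta$. Averaging this inequality and using the convexity of $\Sigma_d$, we find
\[
(1-t)\big(\Psi(\bar p)-\overline{\Psi(p)}\big)\le C\delta.
\]
Thus $\partial_tU+\Psi(\nabla U)\le C\min\{1,\delta/(1-t)\}$. The averaged sum-rule now yields
\[
-\tilde I_d+\Phi_{d,M}\le C\varrho+Cs+C\delta\ln(e/\delta)+o(1).
\]
Let $d\to\infty$ and then $s,\delta\to0$. This proves Theorem~\ref{th:reg}.\hfill$\square$

\section{Time-derivative of the interpolating free entropy}\label{sec:time}
From now on $\nabla$ refers to the input $x$, unless stated otherwise. Sections~\ref{sub:one}--\ref{sub:two} use only the prior law of the weights.

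We need two simple facts about this law. First, each column of $W_l$ depends only on the corresponding column of $G_l$. Second, each row or column $w$ of $W_l$ differs from that of $\tau(G_l)/\sqrt{k_{l-1}}$ by a vector of norm $\prec d^{-1/2}$. Consequently,
\begin{equation}\label{eq:iso}
w\cdot u\prec d^{-1/2}|u|\quad\text{if $u$ is independent of the corresponding row or column of $G_l$.}
\end{equation}

\subsection{Derivatives of one network}\label{sub:one}
It is convenient to add a bias vector to each $z_l$, always evaluated at zero. A \emph{direction} $u$ is a vector in the space of inputs and biases. Clearly $|\partial_uz_l|\prec|u|$.

Let $H=\nu\cdot\chi(z_l)$, with $\chi\in\{\sigma,\rho\}$ and $\nu\in\R^{k_l}$ not depending on $x$. Put $\beta_l=\nu$ and $\beta_m=\partial H/\partial h_m$ for $1\le m<l$, and let $\|\beta\|_\infty=\max_{m,i}|\beta_{m,i}|$. Let $\|u\|_H$ be the maximum of $|\partial_uz_{m,i}|$ over all neurons with $m<l$ and over those with $m=l$ and $\nu_i\neq0$.

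\begin{lemma}\label{lem:der}
The following bounds hold, with implicit factors depending only on the norms $\|W_m\|$:
\begin{gather}
\nabla^2H[u,u']\prec\|\beta\|_\infty|u||u'|,\qquad \nabla^2H[u,u']\prec|\nu|\,\|u\|_H|u'|,\label{eq:d2}\\
\nabla^3H[u,u',u'']\prec\|\beta\|_\infty\big(\|u\|_H|u'|+|u|\,\|u'\|_H\big)|u''|.\label{eq:d3}
\end{gather}
If $\nu$ is independent of $(x,G_1,\dots,G_l)$ and $\|\nu\|_\infty\prec d^{-1/2}$, then $\|\beta\|_\infty\prec d^{-1/2}$.
\end{lemma}
\begin{proof}
Write $\circ$ for the entrywise product, $\chi_l=\chi$, and $\chi_m=\sigma$ for $m<l$. The chain rule gives
\begin{gather}
\beta_{m-1}=W_m^T\big(\chi_m'(z_m)\circ\beta_m\big),\label{eq:back}\\
\partial_u\partial_{u'}z_{m+1}=W_{m+1}\big(\sigma''(z_m)\circ\partial_uz_m\circ\partial_{u'}z_m+\sigma'(z_m)\circ\partial_u\partial_{u'}z_m\big),\label{eq:fwd}\\
\nabla^2H[u,u']=\sum_{m\le l}\sum_i\beta_{m,i}\,\sigma''(z_{m,i})\,\partial_uz_{m,i}\,\partial_{u'}z_{m,i}.\label{eq:hess}
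\end{gather}
By \eqref{eq:back}, $|\beta_m|\prec|\nu|$ and $|\partial_u\beta_m|\prec\|\beta\|_\infty|u|$. By \eqref{eq:fwd}, $|\partial_u\partial_{u'}z_m|\prec\|u\|_H|u'|$ for $m\le l$. The Cauchy--Schwarz inequality applied to \eqref{eq:hess} gives \eqref{eq:d2}. Differentiating \eqref{eq:hess} along $u''$ produces four sums, one for each factor. The same estimates bound each of them by the right side of \eqref{eq:d3}.

We prove the last claim by downward induction on $m$. Let $\Gamma(\cdot)$ be the gradient of $H$ regarded as a function of $z_{m+1}$. It is determined by $\nu,W_{m+2},\dots,W_l$, and $\sup|\Gamma|\prec1$. If $w$ is the $i$th column of $W_{m+1}$, then $\beta_{m,i}=w\cdot\Gamma(z_{m+1})$. The vector $\tilde z=z_{m+1}-h_{m,i}w$ does not involve this column, so $w\cdot\Gamma(\tilde z)\prec d^{-1/2}$ by \eqref{eq:iso}.

Mark with tildes the quantities computed from $\tilde z$. For $s>m$,
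\[
\chi_s'(z_s)\circ\beta_s-\chi_s'(\tilde z_s)\circ\tilde\beta_s=\big(\chi_s'(z_s)-\chi_s'(\tilde z_s)\big)\circ\beta_s+\chi_s'(\tilde z_s)\circ(\beta_s-\tilde\beta_s).
\]
With \eqref{eq:back}, this gives $|\Gamma(z_{m+1})-\Gamma(\tilde z)|\prec|h_{m,i}|\max_{s>m}\|\beta_s\|_\infty$. Finally, $h_{m,i}\prec1$ by the Poincar\'e inequality.
\end{proof}

Call a random $C^2$ function $H$ of $x$ \emph{flat} if it is odd, $|\nabla H|\prec1$ and $\|\nabla^2H\|\prec d^{-1/2}$. By Lemma~\ref{lem:der}, $f$ is flat. So is every $z_{l,a}$: it is linear if $l=1$, and otherwise equals $\nu\cdot\sigma(z_{l-1})$ with $\nu$ a row of $W_l$.

\subsection{Gaussian approximation}
For a flat function $H$, define
\[
\xi_H(x)\coloneqq\int_0^1\E_{\tilde x}\nabla H\big(sx+\sqrt{1-s^2}\,\tilde x\big)\,ds,\qquad \cD_HY\coloneqq\xi_H\cdot\nabla Y,
\]
where $\tilde x$ is an independent copy of $x$. The Gaussian covariance identity reads $\E_x[HY]=\E_x[\cD_HY]$. We have $|\xi_H|\prec1$ and $\|\nabla\xi_H\|\prec d^{-1/2}$. If $H'$ is also flat, it follows that $|\nabla\cD_HH'|\prec d^{-1/2}$. The Poincar\'e inequality then gives
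\begin{equation}\label{eq:gamma}
\cD_HH'-\E_x[HH']\prec d^{-1/2}.
\end{equation}
No independence between $H$ and $H'$ is needed. The next lemma is a second-order Poincar\'e inequality in the sense of \cite{Chatterjee,NP}.

\begin{lemma}\label{lem:clt}
Let $H=(H_1,\dots,H_p)$ have flat coordinates, with $p$ fixed. Let $\mathcal G$ be an independent centered Gaussian vector whose covariance $T$ has unit diagonal. If $\chi\in C^2(\R^p)$ has second derivatives of at most linear growth, then
\[
\E_x\chi(H)-\E\chi(\mathcal G)\prec d^{-1/2}+\max_{i,j}|\E_x[H_iH_j]-T_{ij}|.
\]
\end{lemma}
\begin{proof}
Let $H^s=\sqrt sH+\sqrt{1-s}\,\mathcal G$. By the covariance identity and Gaussian integration by parts,
\[
\frac{d}{ds}\E_{x,\mathcal G}\,\chi(H^s)=\frac12\sum_{i,j}\E_{x,\mathcal G}\big[\partial_{ij}\chi(H^s)(\cD_{H_i}H_j-T_{ij})\big].
\]
Use \eqref{eq:gamma} and $H_i\prec1$.
\end{proof}

\begin{lemma}\label{lem:self}
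For all hidden neurons, $\E_x[z_{l,a}z_{m,i}]-\one\{(l,a)=(m,i)\}\prec d^{-1/2}$.
\end{lemma}
\begin{proof}
We take $m\le l$ and use induction on $l$. Let $w_a$ be row $a$ of $W_l$ and $T=\E_x[h_{l-1}h_{l-1}^T]$. The Poincar\'e inequality gives $\|T\|\prec1$. If $m<l$, apply \eqref{eq:iso} to $w_a\cdot\E_x[h_{l-1}z_{m,i}]$.

If $m=l$, the covariance is $w_a^TTw_i$. Replacing the rows by those of $\tau(G_l)/\sqrt{k_{l-1}}$ costs $\prec d^{-1/2}$. By the Poincar\'e inequality in $G_l$, the result is within $\prec d^{-1/2}$ of $\one\{a=i\}\Tr T/k_{l-1}$. If $l=1$, then $T=I$. Otherwise, the induction hypothesis and Lemma~\ref{lem:clt} with $\chi=\sigma^2$ give $T_{ss}-1\prec d^{-1/2}$.
\end{proof}

An error of order $d^{-1/2}$ for each pair of neurons is too large to be summed over all pairs. We gain precision by iterating Stein's identity.

\begin{lemma}\label{lem:stein}
Let $z=z_{l,a}$, $\xi=\xi_z$ and $\cD=\cD_z$. Then, for every direction $u$,
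\begin{equation}\label{eq:xi}
\cD\xi\prec d^{-1/2},\qquad\cD^2\xi\prec d^{-1},\qquad\nabla^3z[\xi,\xi,u]\prec d^{-1}|u|.
\end{equation}
Let $Y$ be a $C^2$ (respectively $C^3$) function of $x$ with bounded derivatives. Then
\begin{align}
|\E_x\rho(z)Y|+|\E_x\rho'(z)Y|&\prec d^{-1/2}\big(\|Y\|_2+\|\cD Y\|_2\big)+\|\cD^2Y\|_2,\label{eq:S1}\\
|\E_x\rho(z)Y|&\prec d^{-1}\|Y\|_2+d^{-1/2}\big(\|\cD Y\|_2+\|\cD^2Y\|_2\big)+\|\cD^3Y\|_2,\label{eq:S2}
\end{align}
with implicit factors that do not depend on $Y$.
\end{lemma}
\begin{proof}
We first prove \eqref{eq:xi} together with $\cD^2z\prec d^{-1}$. For $l=1$ all these quantities vanish, so let $l\ge2$.

Both $\xi(x)$ and $\nabla z(x)$ have the form $Aw_a$, where $w_a$ is row $a$ of $W_l$, and $A$ is independent of $G_l$ with $\|A\|\prec1$. By \eqref{eq:iso}, both directions satisfy $\|\cdot\|_z\prec d^{-1/2}$. This remains true when the network derivatives are taken at $sx+\sqrt{1-s^2}\tilde x$. Hence \eqref{eq:d3} gives
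\[
\nabla^3z[\xi,\xi,u]\prec d^{-1}|u|,\qquad |\nabla^2\xi[\xi,\xi]|+|\nabla^2\xi[\xi,\nabla z]|\prec d^{-1}.
\]
Since $\cD\xi=(\nabla\xi)\xi$ and $\cD^2\xi=\nabla^2\xi[\xi,\xi]+(\nabla\xi)^2\xi$, we obtain \eqref{eq:xi}.

The gradient of $\cD^2z=\nabla^2z[\xi,\xi]+\nabla z\cdot\cD\xi$ is $\nabla^3z[\xi,\xi,\cdot]+\nabla^2\xi[\xi,\nabla z]$, plus terms that each contain two factors $\nabla\xi$ or $\nabla^2z$. It is therefore $\prec d^{-1}$. As $z$ is odd and $\xi$ is even, $\cD^2z$ is odd. The Poincar\'e inequality gives $\cD^2z\prec d^{-1}$.

Put $\zeta=\cD z-1$. By \eqref{eq:gamma} and Lemma~\ref{lem:self}, $\zeta\prec d^{-1/2}$. For a Lipschitz function $\chi$ with $\E\chi(Z)=0$, let $\cS\chi$ be the bounded solution of $t\,\cS\chi(t)-(\cS\chi)'(t)=\chi(t)$. This solution and its first two derivatives are bounded by $2\|\chi'\|_\infty$ \cite[Lemma 2.4]{CGS}. The covariance identity gives
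\begin{equation}\label{eq:stein}
\E_x[\chi(z)Y]=\E_x[(\cS\chi)'(z)\,\zeta\,Y]+\E_x[\cS\chi(z)\,\cD Y].
\end{equation}
Both $\cS$ and differentiation lower the degree of each Hermite polynomial by one. So $\rho$, $\cS\rho$, $\cS^2\rho$, $(\cS\rho)'$, $\rho'$ and $\cS(\rho')$ are all centered and Lipschitz.

Applying \eqref{eq:stein} twice proves \eqref{eq:S1}. Applying it three times to $\rho$ bounds everything by the right side of \eqref{eq:S2}, except for the term $\E_x[(\cS\rho)'(z)\zeta Y]$. To this term we apply \eqref{eq:stein} once more, with $\zeta Y$ in place of $Y$. It is at most $C\E_x\big[\zeta^2|Y|+|\cD^2z||Y|+|\zeta||\cD Y|\big]$, which proves \eqref{eq:S2}.
\end{proof}

\subsection{Covariances of two coupled networks}\label{sub:two}
Let $(W,W')$ be any coupling of two copies of the prior. Define the overlap matrices
\[
\Omega^{lm}\coloneqq\E_x[z_lz_m'^T]\quad(l,m\ge1),\qquad E^{lm}\coloneqq\E_x[\eta_l\eta_m'^T]\quad(l,m\ge0).
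\]
Write $\delta^{lm}_{ai}=\one\{(l,a)=(m,i)\}$. Given numbers $\omega_{l,a}\in[0,1]$, put
\begin{equation}\label{eq:theta}
\theta_{l,a}\coloneqq d^{-1/2}+\max_{1\le m\le l}\max_i\big|\Omega^{lm}_{ai}-\omega_{l,a}\delta^{lm}_{ai}\big|.
\end{equation}

\begin{proposition}\label{prop:two}
For $l\ge1$ and $0\le m\le l$,
\begin{gather}
\sum_i\big(E^{lm}_{ai}-g(\omega_{l,a})\delta^{lm}_{ai}\big)^2\prec\theta_{l,a}^2,\label{eq:row}\\
b_l^TE^{lm}b_m-\one\{l=m\}\sum_ab_{l,a}^2\,g(\omega_{l,a})\prec\frac1d\sum_a\theta_{l,a}.\label{eq:form}
\end{gather}
\end{proposition}
\begin{proof}
Lemmas~\ref{lem:clt} and~\ref{lem:self}, with $\chi(s,t)=\rho(s)\rho(t)$, give $E^{ll}_{aa}-g(\omega_{l,a})\prec\theta_{l,a}$. It remains to treat the entries with $(m,i)\ne(l,a)$.

Use the notation of Lemma~\ref{lem:stein}. Let $Y=\nu\cdot\eta'_m$, with $|\nu|\le1$ and with $\nu_a=0$ if $m=l$. The derivative of $z'_{s,i}$ in the direction $\xi$ is $\cD z'_{s,i}$. By \eqref{eq:gamma}, it differs from $\Omega^{ls}_{ai}$ by $\prec d^{-1/2}$. Thus $\|\xi\|_Y\prec\theta_{l,a}$ for $m\ge1$. For $m=0$, $Y$ is linear and its higher derivatives vanish. Also
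\begin{align*}
\cD^2Y&=\nabla^2Y[\xi,\xi]+\nabla Y\cdot\cD\xi,\\
\cD^3Y&=\nabla^3Y[\xi,\xi,\xi]+3\nabla^2Y[\xi,\cD\xi]+\nabla Y\cdot\cD^2\xi .
\end{align*}

We have $\|Y\|_2+\|\cD Y\|_2\prec1$. The second bound in \eqref{eq:d2} and \eqref{eq:xi} give $\|\cD^2Y\|_2\prec\theta_{l,a}$, uniformly in $\nu$. So \eqref{eq:S1} yields $\E_x[\rho(z)Y]\prec\theta_{l,a}$. Taking the supremum over $\nu$ proves \eqref{eq:row}.

For \eqref{eq:form}, let $\nu$ be $b_m$, with entry $a$ set to zero if $m=l$. Write $Y_a$ and $\cD_a$ to show the dependence on $a$. Now $\nu$ is deterministic, so $\|\beta\|_\infty\prec d^{-1/2}$ by Lemma~\ref{lem:der}. It follows that $\cD_a^2Y_a\prec d^{-1/2}$ and $\cD_a^3Y_a\prec d^{-1/2}\theta_{l,a}$. By \eqref{eq:S2},
\[
\sum_ab_{l,a}\E_x[\rho(z_{l,a})Y_a]\prec\frac1d\sum_a\big(\theta_{l,a}+\|\cD_aY_a\|_2\big).
\]
The vectors $\xi_{z_{l,a}}$ are the rows of an average of Jacobians of $z_l$, whose operator norm is $\prec1$. Moreover $|\nabla Y_a-\nabla(b_m\cdot\eta'_m)|\prec d^{-1/2}$. Hence $\sum_a\|\cD_aY_a\|_2^2\prec1$, and so $\sum_a\|\cD_aY_a\|_2\prec d^{1/2}\le C\sum_a\theta_{l,a}$.
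\end{proof}

Take $W'=W$ and $\omega_{l,a}=1$. Lemma~\ref{lem:self}, \eqref{eq:expand} and \eqref{eq:form} give
\begin{equation}\label{eq:norm}
\E_xf^2-1\prec d^{-1/2}.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:time}}
Write $\mmse(t,r)=\E|X-\hat X|^2$. From now on $\delta=d^{-1/4}$. Call $(t,r)\in[0,1]\times\cR$ \emph{good} if
\begin{equation}\label{eq:good}
D(t,r)\coloneqq\mmse(t,r)-\mmse(t,r+\delta\one)\le d^{15/8}.
\end{equation}
We have $D\ge0$ and $\mmse\le Cd^2$, so $\int_\cR D\,dr\le C\delta d^2$. The points that are not good therefore have measure at most $Cd^{-1/8}$. Section~\ref{sec:conc} proves the following result.

\begin{theorem}[Concentration of the kernel]\label{th:kernel}
Let $W'$ be a replica. Uniformly over good points, $\E_x[ff']-K(q(t,r))$ tends to $0$ in probability.
\end{theorem}

Differentiating the Poisson weights shows that $\partial_tF$ is $\alpha$ times the information carried by one more example, given $\cF$. That is,
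\begin{equation}\label{eq:new}
\partial_tF=-\alpha\,\E\ln\big\langle e^{-A^2/2-ZA}\big\rangle,\qquad A\coloneqq\frac{\varphi(f(x))-\varphi(f'(x))}{\sqrt\Delta}.
\end{equation}
In particular $\cE$ is bounded. It suffices to show that $\partial_tF\to\alpha J(\kappa)$ along any sequence of good points with $K(q(t,r))\to\kappa$.

For fixed $Z$, the bracket in \eqref{eq:new} lies in $[e^{-C(1+|Z|)},e^{C(1+|Z|)}]$. Approximate the logarithm uniformly by a polynomial on this interval. The expectation becomes that of a $C^2$ function, with bounded derivatives, of the outputs of $W$ and finitely many replicas.

By Lemma~\ref{lem:clt}, \eqref{eq:norm} and Theorem~\ref{th:kernel}, in the limit we may replace these outputs by $\sqrt\kappa Z_0+\sqrt{1-\kappa}Z_i$, $i=1,2,\dots$. This replacement turns \eqref{eq:new} into $\alpha J(\kappa)$. Dominated convergence in $Z$ ends the proof.\hfill$\square$

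\section{Concentration of the overlap matrices}\label{sec:conc}
\subsection{Sensitivity of the output to the weights}
A dot denotes the derivative along a perturbation $\dot G$ of $G$. We have $|\dot W_l|\le Cd^{-1/2}|\dot G|$ and $|\dot X|\prec|\dot G|$. In both cases (A) and (B), $\mu\,\dot W_l^Tb_l=0$.

\begin{lemma}\label{lem:ntk}
Uniformly in $\dot G$, $\|\dot f\|_2\prec d^{-1}|\dot G|$.
\end{lemma}
\begin{proof}
Let $\Gamma_l=\partial f/\partial z_l$, so that $\dot f=\sum_l\Gamma_l^T\dot W_lh_{l-1}$. Lemma~\ref{lem:der} gives $\|\nabla\Gamma_l\|\prec d^{-1/2}$. We first compute $\E_x\Gamma_l$.

Let $u$ be a unit direction in the biases of layer $l$. For $m\ge l$, apply \eqref{eq:S1} to $z=z_{m,a}$ and $Y=\partial_uz$. By \eqref{eq:d2} and \eqref{eq:xi},
\[
\cD Y=\nabla^2z[u,\xi]\prec d^{-1/2},\qquad\cD^2Y=\nabla^3z[\xi,\xi,u]+\nabla^2z[u,\cD\xi]\prec d^{-1}.
\]
Thus $\E_x[\rho'(z)Y]\prec d^{-1/2}\|Y\|_2+d^{-1}$. Summing the squares over $a$, we find
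\[
|\E_x\partial_uh_m-\mu\,\E_x\partial_uz_m|\prec d^{-1/2},
\]
uniformly in $u$. Iterating from $m=l$ to $L$ gives $|\E_x\Gamma_l-\mu^{L-l+1}b_l|\prec d^{-1/2}$. Therefore $|\dot W_l^T\E_x\Gamma_l|\prec d^{-1/2}|\dot W_l|$.

The Poincar\'e inequality, applied to each coordinate, now gives
\[
\big\||\dot W_l^T\Gamma_l|\big\|_2\prec d^{-1/2}|\dot W_l|,\qquad\big\||\dot W_lh_{l-1}|\big\|_4\prec|\dot W_l|.
\]
The function $\dot f$ is odd, and
\[
|\nabla\dot f|\le\sum_l\big(\|\nabla\Gamma_l\||\dot W_lh_{l-1}|+\|\nabla h_{l-1}\||\dot W_l^T\Gamma_l|\big).
\]
The Poincar\'e and H\"older inequalities yield $\|\dot f\|_2\prec d^{-1/2}\sum_l|\dot W_l|$.
\end{proof}

\subsection{Concentration along many directions at once}
We regard $X$ as one vector, with $|X|\le Cd$.

\begin{proposition}\label{prop:unif}
Let $(t,r)$ be good. Let $\mathcal A$ be a deterministic set of matrices with $\|A\|\le1$ and $\ln|\mathcal A|\le Cd\ln d$. Then
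\[
\E\max_{A\in\mathcal A}\big|X^TAX'-\E[X^TAX']\big|\le Cd^{2-1/16}.
\]
\end{proposition}
\begin{proof}
The I-MMSE relation \cite{GSV} shows that, for any signal $S$ and any side information $\mathcal H$ independent of the noise $Z^*$,
\begin{equation}\label{eq:sandwich}
\tfrac\delta2\mmse(S\mid\mathcal H,\sqrt\delta S+Z^*)\le I(S;\sqrt\delta S+Z^*\mid\mathcal H)\le\tfrac\delta2\mmse(S\mid\mathcal H).
\end{equation}

\smallskip\noindent\emph{Step 1: thermal fluctuations.}
Let $A^*\in\mathcal A\cup(-\mathcal A)$ maximize $(X-\hat X)^TAX'$. Given $\cF$, the replica $X'$ is independent of $X$. Revealing $A^*$ lowers a mutual information by at most $\ln(2|\mathcal A|)$. So \eqref{eq:sandwich} gives
\[
\mmse(X\mid\cF,X',A^*)\ge\mmse(t,r+\delta\one)-2\delta^{-1}\ln(2|\mathcal A|).
\]
By \eqref{eq:good}, the vector $X^*=\E[X\mid\cF,X',A^*]$ satisfies $\E|X^*-\hat X|^2\le Cd^{15/8}$. Hence
\[
\E\max_A|(X-\hat X)^TAX'|=\E\big[(X^*-\hat X)^TA^*X'\big]\le Cd^{2-1/16}.
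\]
The same argument bounds $\hat X^TA(X'-\hat X)$. It remains to control $\hat X^TA\hat X$.

Let $\mathcal B$ consist of $0$, $I$ and the matrices $\frac12I\pm\frac14(A+A^T)$, $A\in\mathcal A$. These satisfy $0\preceq B\preceq I$, and $\mathcal B$ is closed under $B\mapsto I-B$. It suffices to bound the fluctuations of $\hat X^TB\hat X$ over $B\in\mathcal B$.

\smallskip\noindent\emph{Step 2: concentration of perturbed free entropies.}
Let $n'$ be the number of examples in \eqref{eq:obs}. For weights $w$, let $S_B(w)$ be the concatenation of
\[
\big(\Delta^{-1/2}\varphi(f_w(x_s))\big)_{s\le n'},\qquad\big(\sqrt{r_j}X_j(w)\big)_{j\in\cJ},\qquad\sqrt{\delta B}\,X(w).
\]
Let $\mathbf Z$ be the concatenation of the noises in \eqref{eq:obs} and a new noise $Z^*$. With $P$ the prior, define
\[
\Lambda_B\coloneqq\E_{Z^*}\ln\int P(dw)\exp\Big(\mathbf Z\cdot(S_B(w)-S_B(W))-\tfrac12|S_B(w)-S_B(W)|^2\Big).
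\]
We claim that, for every $\varepsilon>0$,
\begin{equation}\label{eq:free}
\E\max_B|\Lambda_B-\E\Lambda_B|+\E\max_B|X^TBX-\E X^TBX|\le C_\varepsilon d^{3/2+\varepsilon}.
\end{equation}

Pisier's rotation argument \cite{Pisier} shows that locally Lipschitz functions $H_B$ of a standard Gaussian vector $\mathcal G$ satisfy
\begin{equation}\label{eq:pisier}
\E\max_B|H_B-\E H_B|\le\tfrac\pi2\sqrt{2\ln(2|\mathcal B|)}\ \E\max_B|\nabla_{\mathcal G}H_B|.
\end{equation}
To see this, join $\mathcal G$ to an independent copy $\mathcal G'$ along $\mathcal G\cos\vartheta+\mathcal G'\sin\vartheta$. At each $\vartheta$, the velocity is a standard Gaussian vector independent of the position. Apply the bound for a maximum of Gaussian variables conditionally on the position, and integrate over $\vartheta$.

We average out the randomness of $\Lambda_B$ in four stages.
\begin{enumerate}
\item $\Lambda_B$ is $C(\sqrt{n'}+d)$-Lipschitz in the noises, so \eqref{eq:pisier} applies.
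\item After averaging over the noises, changing one input changes it by at most $C$. By McDiarmid's inequality, it is sub-Gaussian with variance proxy $Cn'$.
\item After averaging over the inputs too, it is a function of $G$ and $n'$. Its derivative along $\dot G$ is the average of $(\bar S-S_B(W))\cdot\dot S_B(W)$, where $\bar S$ is a weighted mean of the vectors $S_B(w)$. The term $\mathbf Z\cdot\dot S_B(W)$ has mean zero and drops out. By Lemma~\ref{lem:ntk}, the derivative is at most $Cn'\|\dot f\|_2+Cd|\dot X|\prec d|\dot G|$, uniformly in $B$. We apply \eqref{eq:pisier} again.
\item Finally, $-\E[\Lambda_B\mid n']$ is a mutual information, and it is $C$-Lipschitz in $n'$.
\end{enumerate}
Each stage contributes at most $C_\varepsilon d^{3/2+\varepsilon}$. The gradient of $X^TBX$ in $G$ is also $\prec d$, uniformly in $B$. This proves \eqref{eq:free}.

\smallskip\noindent\emph{Step 3: quenched fluctuations.}
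By Bayes' rule, $\mathcal I_B\coloneqq\E[\Lambda_0-\Lambda_B\mid\cF]$ is the mutual information of the channel $\sqrt{\delta B}X+Z^*$ when $X$ has the posterior law. Thus $\mathcal I_B\le\frac\delta2\Tr(B\sC)$. This channel is a degraded version of $\sqrt\delta X+Z^*$. So \eqref{eq:sandwich} and $B\preceq I$ give $\E\mathcal I_B\ge\frac\delta2\big(\Tr(B\,\E\sC)-D(t,r)\big)$. Subtracting, for every $B\in\mathcal B$,
\[
\Tr B(\sC-\E\sC)\ge-\Xi,\qquad\Xi\coloneqq D(t,r)+2\delta^{-1}\max_B|\mathcal I_B-\E\mathcal I_B|.
\]
Applying this inequality also to $I-B$ and to $I$ yields
\[
\max_B|\Tr B(\sC-\E\sC)|\le\Tr(\sC-\E\sC)+2\Xi.
\]
The right side has mean $2\E\Xi\le Cd^{15/8}$, by \eqref{eq:good}, \eqref{eq:free} and Jensen's inequality. We conclude with the identity $\hat X^TB\hat X=\E[X^TBX\mid\cF]-\Tr(B\sC)$ and \eqref{eq:free}.
\end{proof}

\subsection{Proof of Theorem~\ref{th:kernel}}
Fix a good point. Compute $\omega_c$ and $e_c$ from $q=q(t,r)$ by \eqref{eq:rec}, and take $\omega_{l,a}=\omega_c$ for $a\in c$ in \eqref{eq:theta}. Let $\mathsf e_l$ be the deterministic diagonal matrix with entry $e_c$ on each class $c$ of layer $l$.

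Call a nonnegative random variable $Q$ \emph{small} if $\E\min(Q,1)\le Cd^{-c_0}$ for some $c_0>0$, uniformly over good points. Sums and square roots of small variables are small. If $Q$ is small and $Q'\prec Q$, then $|Q'|$ is small. We show by induction on $l$ that
\begin{equation}\label{eq:ind}
d^{-1}\big|E^{ms}-\one\{m=s\}\mathsf e_m\big|^2\ \text{ is small for all }m,s\le l.
\end{equation}
For $l=0$ this holds because $E^{00}=I$. Assume it for $l-1$. For $1\le m\le l$, put
\[
\tilde\Omega\coloneqq\sum_{s<m}\mu^{l+m-2s-2}\,k_s^{-1}\,X_{ls}\,\mathsf e_s\,X_{ms}'^T,
\]
omitting terms with a zero coefficient. By \eqref{eq:expand}, \eqref{eq:XP} and the induction hypothesis, $d^{-1}|\Omega^{lm}-\tilde\Omega|^2$ is small. Also $\|\tilde\Omega\|\prec1$.

\smallskip\noindent\emph{The mean of $\tilde\Omega$.}
Permuting hidden neurons within their classes preserves the prior, the function $f$ and the signal-to-noise ratios $r_j$. It therefore preserves the law of $(W,W')$.

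For $m=l$, it follows that $\E\tilde\Omega_{aa}$ is constant on each class $c$. Averaging over $c$ and using the definition of $q_{cc'}$ shows that it equals $\omega_c$. Every entry of $\E\tilde\Omega$ with $(m,i)\neq(l,a)$ is repeated at least $d/C$ times in its row. Since $\|\E\tilde\Omega\|\prec1$, these entries are $\prec d^{-1/2}$.

\smallskip\noindent\emph{The fluctuations of $\tilde\Omega$.}
Let $T=\tilde\Omega-\E\tilde\Omega$. Let $\mathcal P$ be the set of $k_l\times k_m$ matrices with operator norm at most $1$, entries in $d^{-1}\mathbb Z$, and at most one nonzero entry in each row. Then $\ln|\mathcal P|\le Cd\ln d$. For $\Pi\in\mathcal P$, the quantity $\Tr(\Pi^T\tilde\Omega)$ is a deterministic bilinear form in $(X,X')$ of norm at most $C/d$. By Proposition~\ref{prop:unif}, $d^{-1}\max_{\Pi\in\mathcal P}\Tr(\Pi^TT)$ is small.

In each row of $T$, keep one entry of largest absolute value and set the others to zero. The resulting matrix has orthogonal columns, each of norm at most $\|T\|$. Dividing it by $\|T\|$ and rounding its entries toward zero gives an element of $\mathcal P$. Hence
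\[
\sum_a\max_iT_{ai}^2\le\|T\|\max_{\Pi\in\mathcal P}\Tr(\Pi^TT)+C\|T\|^2 .
\]

\smallskip\noindent\emph{Conclusion.}
These estimates show that $d^{-1}\sum_a\theta_{l,a}^2$ is small. Then \eqref{eq:row} proves \eqref{eq:ind} for $E^{lm}$ with $m\le l$. The Nishimori identity gives it for $E^{ml}$, which completes the induction. Finally, by \eqref{eq:expand},
\[
\E_x[ff']=\sum_{l,m=0}^L\mu^{2L-l-m}\,b_l^TE^{lm}b_m .
\]
By \eqref{eq:form} and the Nishimori identity, $|\E_x[ff']-K(q)|$ is small.\hfill$\square$

\section{Conclusion and discussion for activations that are not odd}\label{sec:disc}
Formula \eqref{eq:main} implies a first-order transition that involves all layers at once. Take Gaussian weights, $P_v=\delta_1$ and $\varphi(t)=t$, and let $A=\sum_l\gamma_{l-1}\gamma_l$. Then $\Sigma(q)\ge q^2/4$ and $\kappa\le\min_lq_l^3$. The potential exceeds its value at $q=0$ by at least $A\kappa^{2/3}/4-\alpha\kappa/(2\Delta)$. So at a minimizer, either all $q_l$ vanish or all are at least $A\Delta/(2\alpha)$. The former happens for small $\alpha$ and the latter for large $\alpha$.

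A linear component changes this picture. In Corollary~\ref{cor:tanh} the second layer has no order parameter. Yet if $0<|\mu|<1$, the optimal $q(z)$ is positive for large $|z|$. This agrees with the prediction of \cite{BCNPS2} that shallow layers are learned first.

Two questions remain open. The first is to compute the limit of $\iota_d$, which is an extensive-rank factorization problem with side information on the factors. Theorem~\ref{th:red} would then give an explicit answer for $\tanh$ at every depth and every $\alpha$.

The second concerns activations such as the rectified linear unit. Our proof uses that $\cS^2\rho$ is centered, which fails when the second Hermite coefficient is nonzero. The off-diagonal sum $\sum_{a\ne i}b_{l,a}b_{l,i}(\Omega^{ll}_{ai})^2$ then enters the kernel. It can be of order one even when all the $\theta_{l,a}$ are small, so further order parameters are needed.

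\appendix
\section{Reduction to the regular model}\label{app:approx}
\begin{lemma}\label{lem:cont}
Let $S,S'$ be square-integrable random vectors and $\mathcal H$ any side information, jointly independent of $Z$. Then
\[
\Big|\sqrt{I(S;S+Z\mid\mathcal H)}-\sqrt{I(S';S'+Z\mid\mathcal H)}\Big|\le\sqrt{\E|S-S'|^2/2}.
\]
\end{lemma}
\begin{proof}
Write $S'+Z$ as the sum of $S+\sqrt{1-s}\,Z_1$ and $S'-S+\sqrt s\,Z_2$. The information in two conditionally independent observations is at most the sum of their informations. Information is also concave in the signal-to-noise ratio. Hence
\[
I(S';S'+Z\mid\mathcal H)\le\frac{I(S;S+Z\mid\mathcal H)}{1-s}+\frac{\E|S-S'|^2}{2s}.
\]
Minimize over $s\in(0,1)$, and then exchange $S$ and $S'$.
\end{proof}

We couple the original network $f$ with a regular network $\tilde f$. First sort the last layer so that $v$ is nondecreasing. Empirical laws converge in the quadratic Wasserstein distance. So $\limsup_d\E|v/\sqrt{k_L}-b_L|^2\le\varepsilon_M$, where $\varepsilon_M\to0$ as $M\to\infty$. The same holds for a sorted $\mathcal N(0,I/k_l)$ vector and $b_l$, $l<L$.

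\paragraph{Case (A).}
Write $\sqrt{k_{l-1}}W_l=\tau_0(G_l)$, where $\tau_0$ is the odd quantile transform onto $P_W$. Choose $\tau$ as in (A) with $\E(\tau(Z)-\tau_0(Z))^2\le\varepsilon$, so that $\varrho\le\sqrt\varepsilon$. By independence of the layers,
\[
\E(z_{l,a}-\tilde z_{l,a})^2\le C\varepsilon+C\,\E(z_{l-1,1}-\tilde z_{l-1,1})^2,
\]
with no second term for $l=1$. By oddness, the pairs $(h_{L,a},\tilde h_{L,a})$ are independent and centered given $x$ and the lower layers. Therefore
\begin{equation}\label{eq:couple}
\limsup_d\E(f-\tilde f)^2\le C(\varepsilon+\varepsilon_M),
\end{equation}
with $C$ independent of $\tau$ and $M$.

\paragraph{Case (B).}
For $l=L,\dots,1$ in turn, relabel layer $l-1$ so that $W_l^Tb_l$ is nondecreasing. Before relabeling, this vector is $\mathcal N(0,I/k_{l-1})$ and independent of $(I-b_lb_l^T)W_l$. Thus, after relabeling, the matrices
\[
\tilde W_l=(I-b_lb_l^T)W_l+b_lb_{l-1}^T
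\]
have the law (B) and are independent of $v$ and of the relabelings. Relabeling hidden neurons does not change $f$. We reveal the relabeling of the input coordinates, which changes the information by at most $\ln d!=o(d^2)$.

Now $W_l-\tilde W_l=b_lu_l^T$, with $\limsup_d\E|u_l|^2\le\varepsilon_M$. Hence
\[
|z_l-\tilde z_l|\le\|\tilde W_l\||h_{l-1}-\tilde h_{l-1}|+|u_l\cdot h_{l-1}|.
\]
The Poincar\'e inequality gives $\|u\cdot h_l\|_2\le C|u|\prod_{m\le l}\|W_m\|$ for every $u$. We apply it to the vectors $u_l$ and to $v/\sqrt{k_L}-b_L$. This proves \eqref{eq:couple} with $\varepsilon=0$.

\paragraph{Proof of Theorem~\ref{th:red}.}
By Lemma~\ref{lem:clt} and \eqref{eq:norm}, $\tilde f(x)$ is asymptotically standard Gaussian, and its fourth moment is bounded. By \eqref{eq:couple}, in both cases $f(x)$ converges to $\mathcal N(0,1)$ in the quadratic Wasserstein distance.

Let $\tilde\varphi$ be smooth and compactly supported. Then $\E(\varphi(f)-\tilde\varphi(f))^2\to\E(\varphi(Z)-\tilde\varphi(Z))^2$, and the limit can be made arbitrarily small. By Lemma~\ref{lem:cont}, replacing $\varphi$ by $\tilde\varphi$ changes $I_d$ arbitrarily little in the limit. It also changes $J$ arbitrarily little, uniformly on $[0,1]$. In particular, $J$ is always continuous and concave.

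So we may assume that $\varphi$ is regular. Lemma~\ref{lem:cont}, \eqref{eq:couple} and Theorem~\ref{th:reg} give
\[
\limsup_d|I_d-\Phi_{d,M}|\le C\sqrt{\varepsilon+\varepsilon_M}+C_M\sqrt\varepsilon.
\]
Let $\varepsilon\to0$ and then $M\to\infty$. This proves Theorem~\ref{th:red}, and the same statement in case (A).

\paragraph{Proof of Theorem~\ref{th:main}.}
In case (A) all the entries of $X^\circ$ are independent, so $\Sigma_d(q)=d^{-2}\sum_jN_j\Sigma(q_j)$. Hence $\Phi_{d,M}$ converges as $d\to\infty$. Its limit is \eqref{eq:main} with two changes: $q_L$ is a function on $(0,1)$ with $M$ equal steps, and $\mathsf v$ is replaced by the normalized step approximation of $V_L$.

As $M\to\infty$, the second change has a uniformly vanishing effect. For the first, take any measurable $q_L:(0,1)\to[0,1]$. Its step averages converge to it in measure, and by convexity they do not increase $\int_0^1\Sigma(q_L)$. So the limit is the infimum over all such functions.

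Finally, $J$ is an infimum of affine functions. For each affine function, the minimization over $q_L$ can be done pointwise. We may therefore take $q_L$ to be a function of $V_L$, which gives \eqref{eq:main}.\hfill$\square$

\section{Proofs of the corollaries}
\paragraph{Corollary~\ref{cor:gen}.}
Put $\lambda=1/\Delta$ and let $\Phi(\alpha,\lambda)$ be the right side of \eqref{eq:main}. It is concave in $\alpha$, so it is differentiable outside a countable set. Fix a point of differentiability.

Every limit point $\kappa$ of a minimizing sequence gives a supergradient $\frac12\ln(1+\lambda(1-\kappa))$. Hence this limit point is unique; call it $\kappa^*$, and put $e=1-\kappa^*$. Near-minimizers at $\lambda'\to\lambda$ form a minimizing sequence at $\lambda$. It follows that $\partial_\lambda\Phi=\alpha e/(2+2\lambda e)$.

Let $\pi$ be the conditional law of $f(x_n)$ given $v$, all the inputs and $y_1,\dots,y_{n-1}$. Let $\mathsf i(\pi)$ and $\mathsf m(\pi)$ be the mutual information and the minimum mean-square error of the scalar Gaussian channel with input law $\pi$ and signal-to-noise ratio $\lambda$.

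The total information is concave in $n$ and in $\lambda$. Its last increment in $n$ is $\E\,\mathsf i(\pi)$, and its derivative in $\lambda$ is $\frac n2\E\,\mathsf m(\pi)$. Theorem~\ref{th:main} therefore gives
\[
\E\,\mathsf i(\pi)\to\tfrac12\ln(1+\lambda e),\qquad\E\,\mathsf m(\pi)\to\frac e{1+\lambda e}.
\]

By Appendix~\ref{app:approx}, $f(x_n)^2$ is uniformly integrable. So the laws of $\pi$ are tight in the quadratic Wasserstein space, and the second moments of $\pi$ are uniformly integrable. On that space $\mathsf i$ is continuous, by Lemma~\ref{lem:cont}. So is $\mathsf m=2\partial_\lambda\mathsf i$, by concavity in $\lambda$. The two limits above thus hold as equalities for every limit in law of $\pi$.

Stam's inequality says that $\mathsf i\ge-\frac12\ln(1-\lambda\mathsf m)$, with equality only for Gaussian laws \cite{Carlen}. Its right side is strictly convex in $\mathsf m$. Our two equalities force equality both in Stam's inequality and in Jensen's inequality. Every limit of $\pi$ is therefore almost surely Gaussian with variance $e$. Hence $\E\operatorname{Var}(\pi)\to e$, which is the claim.\hfill$\square$

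\paragraph{Corollary~\ref{cor:tanh}.}
Let $(\cdot,\cdot)_2$ be the part of the inner product coming from the blocks with $l=2$. Let $\Sigma^{(1)}(q)=d^{-2}\sum_jN_j\Sigma(q_j)$, where the sum is over the blocks with $l=1$.

Given $W_1$, the observations with $l=2$ are linear in the Gaussian rows of $\sqrt{k_1}W_2$. Row $a$ contributes information $\frac12\ln\det(I+T_a)\ge\frac12\Tr T_a-\frac14\Tr T_a^2$. Here $T_a$ is the sum of a diagonal matrix of ratios $r_j$ and of one ratio times $(d/k_1)W_1W_1^T$. The total conditional information is thus at least $d^2\big((r,\one)_2-C(r,r)_2\big)$, with $C$ independent of $M$. Using the chain rule and optimizing over $r$,
\[
\Sigma_d(q)\ge\Sigma^{(1)}(q)+(q,q)_2/(4C).
\]
Equality holds when $(q,q)_2=0$, because these observations add at most $d^2(r,\one)_2$ to the information.

Since $g(s)\le s^2$ and $b_2$ is constant, \eqref{eq:rec} shows that the second layer contributes at most $C'(q,q)_2$ to $K(q)$, with $C'$ independent of $M$. Also $|J'|\le1/(2\Delta)$. For $\alpha\le\Delta/(2CC')$, the minimum in $\Phi_{d,M}$ is therefore attained with $(q,q)_2=0$. We pass to the limit as in the proof of Theorem~\ref{th:main}.\hfill$\square$

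\end{document}
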